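# Efficiency of QMLE for logistic regression with many covariates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study efficient estimation of a logistic regression coefficient when the number of Gaussian control variables is proportional to the sample size. The coefficients of the controls and the covariance matrix of the regressors are unrestricted. We give the nuisance index a Gaussian working distribution, integrate it out, and prove local asymptotic normality for the resulting likelihood. The quasi-maximum likelihood estimator (QMLE) is asymptotically normal for fixed coefficients and needs no bias correction. Its variance is the local asymptotic minimax bound over all estimators. For a coefficient local to zero we compute the bound explicitly and show that the bias-corrected maximum likelihood estimator does not attain it.

## 1. Introduction

Consider the logistic regression
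$$
\Pr(y_i=1\mid w_i,x_i)=\Lambda(\alpha w_i+x_i'\beta),\qquad i=1,\dots,n, \tag{1}
$$
where $y_i\in\{0,1\}$, $\Lambda(t)=1/(1+e^{-t})$, $w_i$ is a scalar and $x_i$ is $p\times1$. The parameter of interest is $\alpha$. We let $p/n\to\kappa\in(0,1)$ and do not assume sparsity. The vector $\beta$ therefore cannot be estimated consistently, and its elements are incidental parameters.

The maximum likelihood estimator (MLE) estimates $\beta$ together with $\alpha$, as a fixed effects estimator does in a panel. Sur and Candès [22] showed that it is biased and more variable than classical theory predicts. It also ceases to exist when $\kappa$ exceeds a threshold that is at most $1/2$ [8]. The bias can be removed by rescaling. This leaves open how accurately $\alpha$ can be estimated, since the classical information bound takes no account of $\kappa$.

We use an idea from Bai's [2] analysis of dynamic panels with interactive effects. He gives the individual effects a Gaussian working distribution and integrates them out. He then obtains an efficiency bound from the local likelihood ratios of the integrated model. The QMLE attains that bound, and it remains valid when the effects are fixed constants.

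To apply this idea to (1), stack the observations as $y$, $w$ and $X$. Let $V$ be the column space of $X$, let $P$ be the projection onto $V$, and put $r=(I-P)w$. The vector of indices is
$$
\eta=\alpha w+X\beta=\alpha r+a,\qquad a=\alpha Pw+X\beta\in V .
$$
All incidental parameters are contained in $a$. We proceed as if $a\sim\mathcal N(0,P/\lambda)$, which is Zellner's [26] $g$-prior with an unknown scale. With $f(y\mid t)=\Lambda(t)^y(1-\Lambda(t))^{1-y}$ and $\theta=(\alpha,\lambda)'$, the quasi log-likelihood is
$$
\ell_n(\theta)=\log\int_V\prod_{i=1}^n f(y_i\mid\alpha r_i+a_i)\Big(\frac{\lambda}{2\pi}\Big)^{p/2}e^{-\lambda\|a\|^2/2}\,da. \tag{2}
$$
The QMLE $\hat\theta=(\hat\alpha,\hat\lambda)'$ maximizes (2) over a compact rectangle $\Theta\subset\mathbb R\times(0,\infty)$.

We answer three questions. What is the efficiency bound for $\alpha$ in model (1)? Does the QMLE attain it when $\beta$ is fixed? Does the bias-corrected MLE attain it?

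Two difficulties arise that are absent from the linear panel. The integral in (2) has no closed form, and its dimension is too large for a Laplace approximation. Also, (2) uses the regressors only through $(V,r)$. A bound for all estimators requires a proof that the rest of the data does not help.

Throughout, $\|\cdot\|$ is the Euclidean or Frobenius norm, and $\circ$ is the coordinatewise product. Scalar functions act on vectors coordinatewise. The positive constants $c$ and $C$ do not depend on $n$.

## 2. Assumptions for QMLE

The parameters may depend on $n$. Write $w_i=x_i'\pi_n+\tau_n\xi_i$ for the population regression of $w_i$ on $x_i$, where $\xi_i$ has unit variance. Put $\gamma_n^2=\mathrm{var}\{x_i'(\beta_n+\alpha_n\pi_n)\}$.

**Assumption A**

(i) The observations are iid and satisfy (1) with coefficients $(\alpha_n,\beta_n)$. The vector $(x_i',w_i)'$ is $\mathcal N(0,\Sigma_n)$, with $\Sigma_n$ positive definite.

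(ii) $p/n\to\kappa\in(0,1)$.

(iii) $(\alpha_n,\gamma_n,\tau_n)\to(\alpha,\gamma,\tau)$ with $\gamma,\tau>0$. The point $\theta=(\alpha,\lambda)'$ with $1/\lambda=\gamma^2/\kappa+\alpha^2\tau^2$ is interior to $\Theta$.

This is the design of [22, 27], with two extensions. The coefficient $\alpha_n$ need not be of order $n^{-1/2}$, and $\kappa$ may lie above the threshold for existence of the MLE. Both $\beta_n$ and $\Sigma_n$ are nonrandom and unknown.

We call the following the *working model* and denote it by $\mathbb P_\theta$, suppressing $n$ and $\tau_n$. The space $V$ is uniformly distributed among the $p$-dimensional subspaces of $\mathbb R^n$. Given $V$, the vectors
$$
r\sim\mathcal N(0,\tau_n^2(I-P)),\qquad a\sim\mathcal N(0,P/\lambda)
$$
are independent. Given these, the $y_i$ are independent with probabilities $f(y_i\mid\alpha r_i+a_i)$. The data are $\mathcal D=(y,V,r)$, and (2) is their exact log-likelihood.

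Theorem 2 below shows that
$$
\mathcal I=\lim_n n^{-1}\,\mathbb E_\theta[\nabla\ell_n(\theta)\nabla\ell_n(\theta)']
$$
exists and is positive definite. Define
$$
v=(\mathcal I^{-1})_{11},\qquad J_n(\theta)=-n^{-1}\nabla^2\ell_n(\theta),\qquad \hat v=(J_n(\hat\theta)^{-1})_{11}.
$$

**Theorem 1.** *Under Assumption A,*
$$
\sqrt n(\hat\alpha-\alpha_n)\xrightarrow{d}\mathcal N(0,v),\qquad \hat v\xrightarrow{p}v .
$$

The usual Wald interval based on (2) is thus valid, although $\beta_n$ is not random. Since the theorem holds along all such sequences, the convergence is uniform in $\Sigma_n$ and in the direction of $\beta_n$.

## 3. Local likelihood ratios and efficiency bound

### 3.1 Related literature

The distribution of the MLE was found by Sur and Candès [22]. Zhao, Sur and Candès [27] extended it to arbitrary covariance matrices, for coefficients of order $n^{-1/2}$. Sterzinger and Kosmidis [21] analyze a penalized estimator that exists for every $\kappa<1$. Chen, Liu and Mukherjee [11] construct root-$n$ consistent moment estimators. These papers describe particular estimators and do not give an efficiency bound.

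The closest optimality result is that of Taheri, Pedarsani and Thrampoulidis [23]. Following the treatment of linear regression by Bean et al. [4], they bound the error in estimating the direction of the coefficient vector within the class of convex M-estimators. After a change of variables, their equation is our equation (4). Our results show that the corresponding variance bound holds for all estimators. Barbier et al. [3] find Bayes-optimal errors for the whole coefficient vector when the prior and the design distribution are known. We know of no earlier sharp bound for a coefficient in (1) with unknown covariance matrix, and of no efficient estimator for a coefficient that stays away from zero.

Besides [2], Gaussian distributions for nuisance parameters and related invariance arguments are used for Gaussian models in [1, 10, 12, 19]. Dicker and Erdogdu [13] show that a random effects likelihood remains valid for fixed coefficients in high-dimensional linear regression. Invariance alone does not give our minimax bound, because the Hunt–Stein theorem fails for the full linear group. Giri and Kiefer [15] met the same obstacle for the $R^2$ test. Like them we pass to the triangular group, and Lemma 4 supplies the prior that is then needed.

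The proofs also use the Helffer–Sjöstrand covariance formula [17], the conditioning method of [5, 20], and the cavity method [24]. Time discretization of high-dimensional dynamics is used in a similar way in [9, 14].

### 3.2 The local likelihood ratio

The working model has only two parameters, and both have local rate $n^{-1/2}$. Let $\Delta_n=n^{-1/2}\nabla\ell_n(\theta_n)$.

**Theorem 2.** *Let $p/n\to\kappa\in(0,1)$, $\tau_n\to\tau>0$ and $\theta_n\to\theta$, an interior point of $\Theta$. The matrix $\mathcal I$ exists, depends only on $(\theta,\tau,\kappa)$, and is positive definite. Under $\mathbb P_{\theta_n}$, uniformly over bounded sets of $h\in\mathbb R^2$,*
$$
J_n(\theta_n+h/\sqrt n)=\mathcal I+o_p(1),
$$
$$
\ell_n(\theta_n+h/\sqrt n)-\ell_n(\theta_n)=h'\Delta_n-\tfrac12h'\mathcal Ih+o_p(1).
$$
*Moreover, $\Delta_n\xrightarrow{d}\mathcal N(0,\mathcal I)$ and $\sqrt n(\hat\theta-\theta_n)=\mathcal I^{-1}\Delta_n+o_p(1)$.*

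All proofs are in the Appendix. The main step is to show that the observed information has a nonrandom limit. We express it through a diffusion started at the true value of $a$, which reduces the problem to a law of large numbers. Normality of the score then follows from contiguity.

### 3.3 Efficient score and efficiency bound

Projecting the score for $\alpha$ on the score for $\lambda$ leaves the efficient score
$$
\Delta_{n1}-\mathcal I_{12}\mathcal I_{22}^{-1}\Delta_{n2},
$$
whose limiting variance is $1/v$. Hence $v$ is the bound in the working model. The next theorem shows that it is also the bound in model (1).

Fix $(\alpha,\gamma,\tau)$. Let $\mathcal P_n(K)$ be the set of all models satisfying Assumption A(i) with
$$
\tau_n=\tau,\qquad |\alpha_n-\alpha|+|\gamma_n-\gamma|\le K/\sqrt n .
$$
An estimator $T_n=T_n(y,w,X)$ is *regular* if $\sqrt n(T_n-\alpha_n)$ has the same limit law along every sequence from $\mathcal P_n(K)$, for every $K$.

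**Theorem 3.** *Let $p/n\to\kappa\in(0,1)$ and $\gamma,\tau>0$.*

*(a) For any estimators $T_n$ and any bounded, continuous, nondecreasing $\varphi:[0,\infty)\to[0,\infty)$,*
$$
\lim_{K\to\infty}\liminf_n\sup_{\mathcal P_n(K)}\mathbb E\,\varphi(\sqrt n\,|T_n-\alpha_n|)\ \ge\ \mathbb E\,\varphi(|\mathcal N(0,v)|).
$$

*(b) The limit law of any regular estimator is the convolution of $\mathcal N(0,v)$ with another probability law.*

Combining this with Theorem 1 gives the main conclusion.

**Corollary 1.** *Under Assumption A, the efficiency bound for $\alpha$ is $v$. The QMLE is regular and attains equality in Theorem 3(a).*

### 3.4 An explicit bound and comparison with the MLE

Suppose now that the limit $\alpha$ is zero. This covers tests of significance and the coefficients studied in [22, 27]. For $\rho\ge0$, consider the scalar model
$$
U,Z\ \text{independent }\mathcal N(0,1),\qquad \Pr(Y=1\mid U,Z)=\Lambda(\gamma U),\qquad W=\sqrt\rho\,U+Z. \tag{3}
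$$
Let $m(\rho)=\mathbb E\,\mathrm{var}(U\mid Y,W)$.

**Theorem 4.** *The function $\Psi(\rho)=\rho\,m(\rho)/(1-m(\rho))$ is strictly increasing, and the equation*
$$
\Psi(\rho)=1-\kappa \tag{4}
$$
*has a unique solution $\rho_*>0$. At $\alpha=0$,*
$$
v=\frac{\gamma^2}{\kappa\,\rho_*\,\tau^2}\ \ge\ \frac{1}{1-\kappa}\cdot\frac1{\tau^2\,\mathbb E\Lambda'(\gamma U)}. \tag{5}
$$

The last factor in (5) is the classical information bound. It comes from perturbations of $x_i'\beta$ of order $n^{-1/2}$, and it is unattainable for every $\kappa>0$. Those perturbations are too small, as are the $\ell^2$ perturbations in [2].

We next recall the result for the MLE $\hat\alpha_{ML}$ from [22, 27]. Suppose that $(\kappa,\gamma)$ lies strictly inside the region where the MLE exists asymptotically, and that $\sqrt n\alpha_n=O(1)$. Then
$$
\sqrt n(\hat\alpha_{ML}/\mu_*-\alpha_n)\xrightarrow{d}\mathcal N(0,v_{ML}),\qquad v_{ML}=\frac{\sigma_*^2}{\mu_*^2\tau^2}.
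$$
The positive constants $(\mu_*,\sigma_*,\lambda_*)$ solve
$$
\mathbb E\psi^2=\kappa^2\sigma_*^2,\qquad \mathbb E(U\psi)=0,\qquad \mathbb E(\partial\psi/\partial S)=-\kappa. \tag{6}
$$
Here $S=\mu_*\gamma U+\sqrt\kappa\,\sigma_*Z$, and $\psi=\psi(Y,S)$ is defined by $\psi=\lambda_*\{Y-\Lambda(S+\psi)\}$.

**Corollary 2.** *Throughout this region, $v_{ML}>v$.*

The MLE is therefore inefficient even when its bias factor $\mu_*$ is known.

## 4. Conclusion

We have obtained the efficiency bound for a logistic regression coefficient with proportionally many controls. A two-parameter quasi-likelihood attains it for every $\kappa<1$ and supplies valid standard errors.

The results assume centered Gaussian regressors and no intercept. The explicit formula (5) is for $\alpha=0$; for other values the bound is given by the limiting information and is estimated by $\hat v$. The bound is for an unrestricted covariance matrix, and prior knowledge of that matrix may lower it.

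## Appendix: Proof of results

We use the following standard facts.

* **(F1)** If a density $e^{-\mathcal U}$ on a Euclidean space has $c_1I\preceq\nabla^2\mathcal U\preceq c_2I$, then $\mathrm{var}\,F\le c_1^{-1}\mathbb E\|\nabla F\|^2$ [7]. Its covariance matrix lies between $I/c_2$ and $I/c_1$, the lower bound being the Cramér–Rao inequality.
* **(F2)** In a locally asymptotically normal experiment with nonsingular information $\mathcal I$, the convolution theorem and the local asymptotic minimax theorem hold for the first coordinate with variance $(\mathcal I^{-1})_{11}$. The minimax bound is the supremum over finite sets of local parameters ([25], Theorems 3.11.2 and 3.11.5).
* **(F3)** A solvable locally compact group has Reiter's property [6]. For every compact subset and every $\epsilon>0$, there is a random group element $M$ such that the laws of $NM$ and $M$ are within $\epsilon$ in total variation for all $N$ in that subset.
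* **(F4)** In (3), $m'(\rho)=-\mathbb E[\mathrm{var}(U\mid Y,W)^2]$. This is the identity of [16], applied conditionally on $Y$.

We first construct the working model. Let $P$ be a uniform projection of rank $p$. Independently, take standard normal vectors $g,\xi$, a vector $\varepsilon$ of iid logistic variables, and a standard Brownian motion $B_t$, all in $\mathbb R^n$ and mutually independent. Call $g,\xi,\varepsilon$ and the $B_t$ the *inputs*. Under $\mathbb P_{\theta_n}$, set
$$
a=\lambda_n^{-1/2}Pg,\qquad r=\tau_n(I-P)\xi,\qquad \eta=\alpha_nr+a,\qquad y_i=1\{\eta_i+\varepsilon_i>0\}.
$$

A sequence of random vectors in $\mathbb R^n$ is *elementary* if it is obtained from finitely many inputs by a fixed finite list of operations. Each operation either multiplies a vector by $P$ or applies a fixed Lipschitz function coordinatewise to earlier vectors. A sequence $z$ is *admissible* if, for every $\epsilon>0$, some elementary $\tilde z$ satisfies
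$$
\limsup_n\Pr(\|z-\tilde z\|>\epsilon\sqrt n)\le\epsilon .
$$

**Lemma 1.** *(a) For finitely many admissible vectors, the joint empirical distribution of their coordinates converges in probability, in the 2-Wasserstein distance, to a nonrandom law. In particular, their inner products divided by $n$ converge to constants.*

*(b) Admissibility is preserved by $P$ and by coordinatewise continuous functions of at most linear growth.*

*Proof.* We first prove (a) for elementary vectors, by induction on the list of operations. At each stage we keep orthogonal vectors $e_1,\dots,e_k$ of length $\sqrt n$, each lying in $V$ or in $V^\perp$. Let $\mathcal F$ be generated by these vectors and the inputs. The induction hypothesis has two parts:

* Given $\mathcal F$, the restriction of $P$ to the orthogonal complement of the $e_j$ is a uniform projection of rank $p-O(1)$.
* Up to errors $o_p(\sqrt n)$, the vectors computed so far are $\mathcal F$-measurable, and they satisfy (a) jointly with the $e_j$.

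This holds at the start with $k=0$, and a Lipschitz operation preserves it.

To multiply an $\mathcal F$-measurable $z$ by $P$, write $z=\sum_jc_je_j+z^\perp$. The coefficients $c_j=z'e_j/n$ converge to constants, and so does $\|z^\perp\|/\sqrt n$. Call the last limit $s$. If $s=0$, then $Pz=\sum_{e_j\in V}c_je_j+o_p(\sqrt n)$, and we leave $\mathcal F$ unchanged.

If $s>0$, rotation invariance gives, conditionally on $\mathcal F$,
$$
Pz^\perp=\chi z^\perp+\sqrt{\chi(1-\chi)}\,\|z^\perp\|\,o .
$$
Here $\chi$ is a beta variable that tends to $\kappa$, and $o$ is a uniform unit vector orthogonal to $z^\perp$ and the $e_j$. Thus
$$
Pz^\perp=\kappa z^\perp+s\sqrt{\kappa(1-\kappa)}\,\tilde g+o_p(\sqrt n),
$$
with $\tilde g$ standard normal and independent of $\mathcal F$. The joint empirical distribution therefore still converges. Add the normalized vectors $Pz^\perp$ and $(I-P)z^\perp$ to the $e_j$. The conditional law of $P$ is invariant under the rotations that fix the enlarged list, which completes the induction. The limit laws depend on $p$ only through $\kappa$.

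For admissible vectors, the limit laws of the elementary approximations form a Cauchy family. This gives (a).

Part (b) is immediate for $P$ and for Lipschitz functions. A continuous function of linear growth can be approximated uniformly on any ball by Lipschitz functions with a common linear growth bound. Coordinates outside a large ball contribute little to the normalized squared error, because Wasserstein convergence gives uniform square integrability. □

If $a$ were observed, the log-likelihood would be, up to a constant,
$$
\ell^c(\theta)=\sum_i\log f(y_i\mid\alpha r_i+a_i)+\frac p2\log\lambda-\frac\lambda2\|a\|^2 .
$$
Its derivatives are
$$
\nabla\ell^c=\begin{pmatrix}r'(y-\Lambda(\eta))\\ (p/\lambda-\|a\|^2)/2\end{pmatrix},\qquad
-\nabla^2\ell^c=\mathrm{diag}\Big(\sum_ir_i^2\Lambda'(\eta_i),\ \frac p{2\lambda^2}\Big).
$$
Differentiating (2) gives
$$
\nabla\ell_n=\mathbb E_\theta(\nabla\ell^c\mid\mathcal D),\qquad
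nJ_n=\mathbb E_\theta(-\nabla^2\ell^c\mid\mathcal D)-\mathrm{var}_\theta(\nabla\ell^c\mid\mathcal D). \tag{7}
$$

For $k=1,2,3$, all moments of $n^{-k/2}\nabla^k\ell^c$ are bounded. For $k=1$ this follows from Hoeffding's inequality given $(r,a)$ and from the moments of $\chi_p^2$. For $k=2,3$ the quantity is at most $C(1+\|r\|/\sqrt n)^k$. Each derivative of $\ell_n$ is a polynomial in conditional expectations of products of derivatives of $\ell^c$, with the same total order. Hence, uniformly for $\theta$ in compact sets,
$$
\mathbb E_\theta\|n^{-k/2}\nabla^k\ell_n(\theta)\|^q\le C_q,\qquad k=1,2,3,\quad q<\infty. \tag{8}
$$

**Lemma 2.** *Under $\mathbb P_{\theta_n}$, $J_n(\theta_n)$ converges in $L^1$ to a constant matrix $\mathcal I$ that depends only on $(\theta,\tau,\kappa)$.*

*Proof.* The vectors $a$, $r$ and $\eta$ are admissible. So is $y$: replacing the indicator by a linear ramp of width $\delta$ changes an expected fraction $O(\delta)$ of the coordinates. By Lemma 1, $n^{-1}r'(r\circ\Lambda'(\eta))$ converges in probability to a constant. It is bounded in $L^2$, so the convergence holds in $L^1$ and passes to its conditional expectation. This handles the first term of $J_n$ in (7).

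For the second term, let $F(a)=(c_1,c_2)\nabla\ell^c$ for fixed $c_1,c_2$. Given $\mathcal D$, the vector $a$ has density proportional to $e^{-\mathcal U}$ on $V$. With derivatives in $a$ taken within $V$,
$$
\begin{aligned}
\nabla\mathcal U(a)&=\lambda_na-P\{y-\Lambda(\alpha_nr+a)\},\\
H(a)z:=\nabla^2\mathcal U(a)z&=\lambda_nz+P\{\Lambda'(\alpha_nr+a)\circ z\},\\
\nabla F(a)&=-c_1P\{r\circ\Lambda'(\alpha_nr+a)\}-c_2a .
\end{aligned}
$$
The eigenvalues of $H$ lie in $[\lambda_n,\lambda_n+1/4]$. Define
$$
da_t=-\nabla\mathcal U(a_t)\,dt+\sqrt2\,P\,dB_t,\qquad a_0=a,
$$
$$
\dot\nu_t=-H(a_t)\nu_t,\qquad \nu_0=\nabla F(a_0).
$$
Given $\mathcal D$, the diffusion is stationary, because the true $a$ is a draw from its own conditional distribution.

Let $\mathcal S_t$ be the semigroup of the diffusion. Integration by parts gives
$$
\frac d{dt}\mathbb E(F\,\mathcal S_tF\mid\mathcal D)=-\mathbb E(\nabla F'\nabla\mathcal S_tF\mid\mathcal D).
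$$
Also, $\nu_t$ is the derivative of $a_t$ with respect to $a_0$ in the direction $\nu_0$. Integrating over $t$ yields the Helffer–Sjöstrand formula
$$
n^{-1}\mathrm{var}(F\mid\mathcal D)=\int_0^\infty\mathbb E\{K_n(t)\mid\mathcal D\}\,dt,\qquad K_n(t)=n^{-1}\nabla F(a_t)'\nu_t. \tag{9}
$$
We have $\|\nu_t\|\le e^{-\lambda_nt}\|\nu_0\|$ and $\|\nabla F(a)\|\le C(\|r\|+\|a\|)$. So the $L^2$ norm of $K_n(t)$ is at most $Ce^{-ct}$. It suffices to show that $K_n(t)$ converges in $L^1$ to a constant for each fixed $t$.

The drift has a bounded Lipschitz constant, and increments of $a_t$ over time $\delta\le1$ have $L^2$ norm at most $C\sqrt{\delta n}$. By Gronwall's inequality, the Euler scheme with step $\delta$ approximates $a_t$ within $C_t\sqrt{\delta n}$ in $L^2$. The Euler iterates are admissible, and hence so is $a_t$.

Now expand
$$
K_n(t)=\sum_{k\ge0}(-1)^k\int_{0<t_1<\dots<t_k<t}n^{-1}\nabla F(a_t)'H(a_{t_k})\cdots H(a_{t_1})\nabla F(a_0)\,dt_1\cdots dt_k .
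$$
The map $(\eta,z)\mapsto\Lambda'(\eta)z$ is continuous with linear growth. By Lemma 1, each integrand converges in probability to a constant at fixed times. Its $L^2$ norm is at most $C^{k+1}$, and the region of integration has volume $t^k/k!$. Dominated convergence proves the claim.

The elementary approximations can be built with $(\theta,\tau)$ in place of $(\theta_n,\tau_n)$. All limits therefore depend only on $(\theta,\tau,\kappa)$. □

By the information identity, this limit is the matrix $\mathcal I$ defined in Section 2.

**Lemma 3.** *Let $\tilde y=2y-1$ and*
$$
\Xi_n=\big(r'\tilde y/(\|r\|\sqrt n),\ \|P\tilde y\|^2/n\big).
$$
*On any compact subset of $\mathbb R\times(0,\infty)$ there are functions $\mu_n$ such that, for large $n$,*
$$
\|\mu_n(\theta)-\mu_n(\tilde\theta)\|\ge c\|\theta-\tilde\theta\|,\qquad \mathbb E_\theta\|\Xi_n-\mu_n(\theta)\|^6\le Cn^{-3}.
$$

*Proof.* The vectors $e_1=a/\|a\|$ and $e_2=r/\|r\|$ form a uniform orthonormal pair, independent of the two lengths. Obtain them by Gram–Schmidt from independent standard normal vectors $z_1,z_2$. Put
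$$
s_1=\sqrt{p/(n\lambda)},\qquad s_2=\alpha\tau_n\sqrt{1-p/n}.
$$
Then $\|\sqrt ne_k-z_k\|$ and $\|\eta-s_1z_1-s_2z_2\|$ are bounded in every $L^q$.

The conditional mean of $\tilde y$ is $\tanh(\eta/2)$, a bounded Lipschitz function of $\eta$. Hoeffding's inequality and the moment bounds for iid sums give
$$
\hat b_k:=e_k'\tilde y/\sqrt n=b_k+O_{L^q}(n^{-1/2}),\qquad b_k=\mathbb E\big[Z_k\tanh\{(s_1Z_1+s_2Z_2)/2\}\big],
$$
where $Z_1,Z_2$ are independent $\mathcal N(0,1)$.

Given $(a,r,y)$, the matrix $P-e_1e_1'$ is a uniform projection of rank $p-1$ in $\{e_1,e_2\}^\perp$. Therefore
$$
\|P\tilde y\|^2/n=\hat b_1^2+\chi(1-\hat b_1^2-\hat b_2^2),
$$
where $\chi$ is a beta variable equal to $p/n+O_{L^q}(n^{-1/2})$. The moment bound follows with
$$
\mu_n=\big(b_2,\ b_1^2+(p/n)(1-b_1^2-b_2^2)\big).
$$

The map $s\mapsto b$ is the gradient of $2\mathbb E\log\cosh\{(s_1Z_1+s_2Z_2)/2\}$, whose Hessian is positive definite. Also, $b_1$ is bounded away from zero. Hence each of the maps $\theta\mapsto s\mapsto b\mapsto\mu_n$ has a Lipschitz inverse, uniformly in $n$. □

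**Proof of Theorem 2.** Write $\theta_{n,h}=\theta_n+h/\sqrt n$ and $L_n(h)=\exp\{\ell_n(\theta_{n,h})-\ell_n(\theta_n)\}$. Jensen's inequality and the formula for $\nabla^2\ell^c$ give
$$
\log L_n(h)\ge\mathbb E_{\theta_n}\{\ell^c(\theta_{n,h})-\ell^c(\theta_n)\mid\mathcal D\}\ge h'\Delta_n-C\|h\|^2(1+\|r\|^2/n).
$$
Thus $\inf_{\|h\|\le K}L_n(h)$ is bounded away from zero in probability. The same argument applies with $\theta_n$ and $\theta_{n,h}$ exchanged, so the two sequences of laws are mutually contiguous. By Lemma 2, $J_n(\theta_{n,h})\to\mathcal I$ in $\mathbb P_{\theta_n}$-probability for each $h$.

Let $A$ be the event that this infimum is at least $\epsilon$. By (8),
$$
\mathbb E_{\theta_n}\Big[1_A\int_{\|h\|\le K}\|\nabla_hJ_n(\theta_{n,h})\|^4dh\Big]\le\frac1\epsilon\int_{\|h\|\le K}\mathbb E_{\theta_{n,h}}\|\nabla_hJ_n(\theta_{n,h})\|^4dh=O(1).
$$
Morrey's inequality shows that the $1/2$-Hölder seminorm of $h\mapsto J_n(\theta_{n,h})$ is $O_p(1)$. The convergence is therefore uniform on bounded sets, and Taylor's formula gives the likelihood expansion.

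The sequence $\Delta_n$ is tight. By contiguity and Le Cam's first lemma, every subsequential limit $\Delta$ satisfies $\mathbb E\exp(h'\Delta-h'\mathcal Ih/2)=1$ for all $h$. Hence $\Delta\sim\mathcal N(0,\mathcal I)$.

We next exclude large $h$, in the manner of [18]. Apply Lemma 3 on a compact neighborhood of $\Theta$, and put
$$
A_K=\{\|\Xi_n-\mu_n(\theta_n)\|\le cK/(2\sqrt n)\}.
$$
Then $\mathbb P_{\theta_n}(A_K^c)\le CK^{-6}$, and $\mathbb P_{\theta_{n,h}}(A_K)\le C\|h\|^{-6}$ for $\|h\|\ge K$.

On a unit square, the supremum of $L_n$ is at most the integral of
$$
L_n+|\partial_1L_n|+|\partial_2L_n|+|\partial_1\partial_2L_n| .
$$
Cover $\mathcal H_K=\{h:\theta_{n,h}\in\Theta,\ \|h\|\ge K+2\}$ by lattice squares. A change of measure, the Cauchy–Schwarz inequality and (8) give
$$
\mathbb E_{\theta_n}\Big[1_{A_K}\sup_{\mathcal H_K}L_n\Big]\le C\int_{\|h\|\ge K}\|h\|^{-3}dh\le C/K .
$$
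Consequently, for $K\ge1$,
$$
\mathbb P_{\theta_n}\Big(\sup_{\mathcal H_K}L_n\ge1/2\Big)\le C/K. \tag{10}
$$

If $h'\mathcal Ih=0$ for some $h\neq0$, then $L_n(th)\to1$ in probability for every $t$, which contradicts (10). So $\mathcal I$ is positive definite. Since $L_n(0)=1$, (10) also gives $\sqrt n(\hat\theta-\theta_n)=O_p(1)$. Maximizing the uniform quadratic expansion gives the representation of $\hat\theta$. □

**Proof of Theorem 1.** Under Assumption A, the vector $u=X(\beta_n+\alpha_n\pi_n)/\gamma_n$ is standard normal. The space $V$ is spanned by $u$ and $p-1$ other independent standard normal vectors. Moreover,
$$
r=\tau_n(I-P)\xi,\qquad a=\gamma_nu+\alpha_n\tau_nP\xi .
$$
So $(V,r)$ has the same law as in the working model. Given $(V,r)$, the law of $a$ is rotation invariant in $V$, and the law of $\|a\|$ does not depend on $(V,r)$. It follows that the conditional law of $\mathcal D$ given $\|a\|$ is the same in the true model and in every working model with coefficient $\alpha_n$.

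Put $\sigma_n^2=\gamma_n^2n/p+\alpha_n^2\tau_n^2$, which tends to $\sigma^2=1/\lambda$, and let $\zeta_n=\|a\|-\sigma_n\sqrt p$. In the true model,
$$
\|a\|^2\overset d=(\gamma_n\chi_n+\alpha_n\tau_ng_1)^2+\alpha_n^2\tau_n^2\sum_{j=2}^pg_j^2,
$$
where the chi variable $\chi_n$ and the standard normal $g_j$ are independent. Hence
$$
\zeta_n=k(\chi_n-\sqrt n)+\tilde\zeta_n+o_p(1),\qquad k=\gamma/(\sigma\sqrt\kappa)>0,
$$
where $\tilde\zeta_n$ depends only on the $g_j$ and has a normal, possibly degenerate, limit. The derivative of $\zeta_n$ with respect to $\chi_n$ tends in probability to $k$, uniformly for bounded $\chi_n-\sqrt n$. The density of $\chi_n-\sqrt n$ converges locally uniformly to that of $\mathcal N(0,1/2)$. A change of variables given the $g_j$, followed by Scheffé's lemma, shows that $\zeta_n$ converges in total variation to a nondegenerate normal law.

In the working model with $\lambda^{-1/2}=\sigma_n+t/\sqrt p$, the variable $\zeta_n$ converges in total variation to $\mathcal N(t,\sigma^2/2)$.

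For a bounded continuous function $\phi$, define
$$
G_n(z)=\mathbb E\{\phi(\sqrt n(\hat\alpha-\alpha_n),\hat v)\mid\zeta_n=z\}-\mathbb E\,\phi(\mathcal N(0,v),v),
$$
with $G_n=0$ outside the range of $\zeta_n$. This function is common to all the models just considered. Let $G$ be a weak-$*$ limit point of $G_n$ in $L^\infty(\mathbb R)$. By Theorem 2,
$$
\int G\,d\mathcal N(t,\sigma^2/2)=0\quad\text{for every }t.
$$
Completeness of the normal location family gives $G=0$. Since the true density of $\zeta_n$ converges in $L^1$, we obtain $\mathbb EG_n(\zeta_n)\to0$ in the true model. □

For the lower bound we show that the working model is, asymptotically, a mixture of true models. Write an $n\times p$ standard normal matrix as $X_0=QR$, with $Q'Q=I_p$ and $R$ upper triangular with positive diagonal. By the Bartlett decomposition, $Q$ is uniform and independent of $R$. The entries of $R$ are independent, with $R_{jj}^2\sim\chi^2_{n-j+1}$ and $R_{jk}\sim\mathcal N(0,1)$ for $k>j$.

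**Lemma 4.** *Let $s_n\to s>0$. There is a random $b\in\mathbb R^p$, independent of $X_0$, such that*
$$
\|b\|^2=s_n^2p/n+O_p(n^{-1/2}),
$$
*and the total variation distance between the law of $Rb$ and $\mathcal N(0,s_n^2I_p)$ tends to zero.*

*Proof.* Take iid standard normal $g_j$ and put $d_{p+1}=s_n^2$. For $j=p,\dots,1$, define
$$
b_j=g_j\sqrt{d_{j+1}/(n-j+1)},\qquad d_j=\max(d_{j+1}-b_j^2,\,0).
$$
With probability tending to one, $\max_jg_j^2<n-p$. No truncation at zero then occurs, and
$$
d_j=s_n^2-\sum_{k\ge j}b_k^2=s_n^2\prod_{k\ge j}\Big(1-\frac{g_k^2}{n-k+1}\Big).
$$
For $j=1$ the product has mean $1-p/n$ and variance $O(1/n)$. This proves the claim about $\|b\|$.

Let $\mathcal F_j$ be generated by the $g_k$ and the rows $k$ of $R$ with $k\ge j$. Put $\epsilon_j=R_{jj}^2/(n-j+1)-1$. Suppose no truncation has occurred at an index above $j$. Given $\mathcal F_{j+1}$ and $R_{jj}$, the variable $(Rb)_j$ is then centered normal with variance
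$$
d_{j+1}(1+\epsilon_j)+\sum_{k>j}b_k^2=s_n^2+d_{j+1}\epsilon_j .
$$

If an earlier truncation has occurred, or if $|\epsilon_j|>1/2$, replace $(Rb)_j$ by an independent $\mathcal N(0,s_n^2)$ variable and add that variable to $\mathcal F_j$. The probability of any replacement tends to zero.

After this change, the law of coordinate $j$ given $\mathcal F_{j+1}$ is a mixture of the laws $\mathcal N(0,s_n^2(1+x))$. The mixing variable satisfies $|x|\le1/2$, $\mathbb Ex=O(1/n)$ and $\mathbb Ex^2=O(1/n)$. With $\tilde x$ an independent copy of $x$, the chi-square divergence of the mixture from $\mathcal N(0,s_n^2)$ is
$$
\mathbb E(1-x\tilde x)^{-1/2}-1=\tfrac12(\mathbb Ex)^2+O\{(\mathbb Ex^2)^2\}=O(n^{-2}).
$$
By the chain rule and convexity, the Kullback–Leibler divergence of the modified vector from $\mathcal N(0,s_n^2I_p)$ is $O(1/n)$. Pinsker's inequality completes the proof. □

**Proof of Theorem 3.** Put $\theta_n=(\alpha,\lambda_n)'$ with $1/\lambda_n=\gamma^2n/p+\alpha^2\tau^2$. Fix $h$ and write $\theta_{n,h}=(\alpha_h,\lambda_h)'$. Draw $b$ from Lemma 4 with $s_n^2=1/\lambda_h-\alpha_h^2\tau^2$. Then $\|b\|=\gamma+O_p(n^{-1/2})$.

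Let $\mathcal G$ be the group of matrices
$$
M=\begin{pmatrix}A&d\\0&1\end{pmatrix},
$$
where $A$ is $p\times p$ upper triangular with positive diagonal and $d\in\mathbb R^p$. Draw $M\in\mathcal G$ independently, from a law chosen below. With $\xi$ an independent standard normal vector, generate
$$
(X,w)=(X_0,\tau\xi)M,\qquad \eta=\alpha_h\tau\xi+X_0b,
$$
and draw $y$ from the indices $\eta$.

Given $(b,M)$, these data satisfy Assumption A(i) with $\beta_n=A^{-1}(b-\alpha_hd)$ and $(\alpha_n,\gamma_n,\tau_n)=(\alpha_h,\|b\|,\tau)$. We have thus defined a prior on true models. Its mass outside $\mathcal P_n(K)$ tends to zero as $n\to\infty$ and then $K\to\infty$.

Since $r=\tau(I-QQ')\xi$, we can write
$$
(X,w)=(Q,r)\,NM,\qquad N=\begin{pmatrix}R&\tau Q'\xi\\0&1\end{pmatrix}\in\mathcal G .
$$
The group $\mathcal G$ is solvable. Apply (F3) with $\epsilon=1/n$ and a compact set that contains $N$ with probability at least $1-1/n$. This gives a law for $M$ that does not depend on $h$. At a cost $o(1)$ in total variation, we may replace $NM$ by a copy $\tilde M$ of $M$ that is independent of all other variables.

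Next, $\eta=\alpha_hr+a$ with $a=Q(Rb+\alpha_h\tau Q'\xi)$. The vector $Rb$ is independent of $(Q,\xi)$. By Lemma 4, we may replace it by an independent $\mathcal N(0,s_n^2I_p)$ vector at a further cost $o(1)$. Then, given $(Q,r)$, the vector $a$ is $\mathcal N(0,P/\lambda_h)$.

The mixture law of $(y,w,X)$ is therefore within $o(1)$ in total variation of the law generated as follows:

1. Draw $(y,V,r)$ from $\mathbb P_{\theta_{n,h}}$.
2. Choose a uniform orthonormal basis $Q$ of $V$, and draw $\tilde M$.
3. Report $y$ and $(X,w)=(Q,r)\tilde M$.

Steps 2 and 3 do not involve $h$. Thus $T_n$ defines a randomized estimator in the working model, whose law at each $h$ is within $o(1)$ of its law under the mixture.

For a finite set of values of $h$, the mixture risks are at most the supremum over $\mathcal P_n(K)$ plus $\sup\varphi$ times the prior mass outside $\mathcal P_n(K)$. Part (a) follows from Theorem 2 and (F2).

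If $T_n$ is regular, its convergence is uniform on each $\mathcal P_n(K)$. It then has the same limit law under every mixture, so the randomized estimator is regular in the working model. Part (b) follows from (F2). □

**Proof of Theorem 4.** Given $(Y,W)$, the negative log density of $U$ has second derivative at least $1+\rho$. So $\mathrm{var}(U\mid Y,W)\le1/(1+\rho)$ by (F1). Also $m(\rho)<1/(1+\rho)$, because $Y$ and $U$ are correlated given $W$. By (F4),
$$
(\log\Psi)'=\frac1\rho+\frac{m'}{m(1-m)}\ge\frac1\rho-\frac1{(1+\rho)(1-m)}>0 .
$$
Thus (4) has at most one solution. The argument below produces one.

We work under $\mathbb P_\theta$ with $\theta=(0,\kappa/\gamma^2)'$. Put $u=a/\gamma$, so that $u\sim\mathcal N(0,P/\kappa)$ given $V$. The conditional law of $u$ given $\mathcal D$ does not involve $r$. Let $\bar u$ be its mean. By (F1), its covariance matrix lies between $P/(\kappa+\gamma^2/4)$ and $P/\kappa$.

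*Step 1: the average conditional variance converges.* Let $u^{(t)}=a_t/\gamma$, with $a_t$ the diffusion of Lemma 2. By Lemma 1, $u'u^{(t)}/n$ converges in $L^1$ to a constant for each $t$. The Poincaré inequality in (F1) gives
$$
|\mathbb E(u'u^{(t)}\mid\mathcal D)-\|\bar u\|^2|\le Cne^{-ct}.
$$
Hence $\|\bar u\|^2/n$ converges in $L^1$ to a constant, which we write as $1-m_0$. Since $\|u\|^2/n\to1$, the lower bound on the covariance gives $m_0>0$.

Let $\delta$ and $\tilde\delta$ be conditionally independent copies of $u-\bar u$. By (F1), the conditional variances of $\|\delta\|^2$ and $\delta'\tilde\delta$ are $O(n)$. Therefore
$$
\|\delta\|^2/n\xrightarrow{p}m_0,\qquad \delta'\tilde\delta/n\xrightarrow{p}0. \tag{11}
$$

*Step 2: removing one observation.* Let the subscript $-$ denote deletion of the first coordinate. Almost surely, there is a unique $q\in V_-$ such that $V=\{(q'z,z):z\in V_-\}$. The space $V_-$ is uniform. Given $V_-$, the law of $q$ is rotation invariant, and $\|q\|^2/(1+\|q\|^2)=P_{11}\to\kappa$ in probability. Thus
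$$
q=\{1+o_p(1)\}\,\tilde g/\sqrt{(1-\kappa)n},
$$
where $\tilde g$ is standard normal in $V_-$ and the factor in braces is a scalar.

Define a second law $\mathbb P^*$. Under it, $(V_-,u_-,y_-)$ follows the working model with $n-1$ observations. The vector $q$ has the law above and is independent of $(u_-,y_-)$ given $V_-$. Finally, $u_1=q'u_-$ and $y_1$ is drawn from $f(\cdot\mid\gamma u_1)$. Comparing the two Gaussian densities of $u_-$ gives
$$
d\mathbb P_\theta/d\mathbb P^*=\sqrt{1+\|q\|^2}\;e^{-\kappa u_1^2/2}. \tag{12}
$$
Since $\|q\|$ is tight under both laws, convergence in $\mathbb P^*$-probability implies convergence in $\mathbb P_\theta$-probability.

Apply (11) to the model with $n-1$ observations, and let $\bar u^*$ be the conditional mean in that model. Put $v_0=m_0/(1-\kappa)$. Expanding the square with two conditional copies and integrating over $q$ shows that, for every $t$,
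$$
\mathbb E^*\Big|\mathbb E^*\big(e^{\mathrm itq'(u_--\bar u^*)}\mid V,y_-\big)-e^{-t^2v_0/2}\Big|^2\to0 .
$$
So under $\mathbb P^*$ the law of $u_1$ given $(V,y_-)$ is $\mathcal N(q'\bar u^*,v_0)$, up to $o_p(1)$ in the bounded Lipschitz distance. The center $q'\bar u^*$ is tight.

By (12), the corresponding conditional law under $\mathbb P_\theta$ is asymptotically $\mathcal N(\omega,D)$, where
$$
1/D=\kappa+(1-\kappa)/m_0,\qquad \omega=Dq'\bar u^*/v_0. \tag{13}
$$
Unconditionally, $u_1\xrightarrow{d}\mathcal N(0,1)$. Characteristic functions then show that $D\le1$ and $\omega\xrightarrow{d}\mathcal N(0,1-D)$.

Write $D=1/(1+\rho)$. Then $(u_1,y_1,\omega)$ converges in law to $(U,Y,\mathbb E(U\mid W))$ in (3). Conditioning also on $y_1$ multiplies the conditional law by the positive, bounded, Lipschitz function $f(y_1\mid\gamma u_1)$. Hence conditional means given $\mathcal D$ of bounded Lipschitz functions of $u_1$ converge in law to their counterparts given $(Y,W)$.

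Let $\bar U=\mathbb E(U\mid Y,W)$. Since $\mathbb Eu_1^4$ is bounded, truncation gives $\mathbb E\bar u_1^2\to\mathbb E\bar U^2=1-m(\rho)$. By exchangeability, $m_0=m(\rho)<1$. Substitution in (13) gives (4). Thus $\rho=\rho_*$ and
$$
m_0=\frac{1-\kappa}{1-\kappa+\rho_*}.
$$

*Step 3: the information.* Let $e=y-\Lambda(\gamma u)$ and $\bar e=\mathbb E(e\mid\mathcal D)$. By (7), the score for $\alpha$ is $r'\bar e$. Neither $\bar e$ nor the score for $\lambda$ depends on $r$. Therefore
$$
\mathcal I_{12}=0,\qquad \mathcal I_{11}=\tau^2\lim n^{-1}\mathbb E\|(I-P)\bar e\|^2 .
$$
The identity $\mathbb E(\nabla\mathcal U\mid\mathcal D)=0$ gives $\gamma P\bar e=\kappa\bar u$. The same integration by parts in the scalar model gives
$$
\gamma\,\mathbb E\{Y-\Lambda(\gamma U)\mid Y,W\}=(1+\rho)\{\bar U-\mathbb E(U\mid W)\}. \tag{14}
$$
At $\rho=\rho_*$, the right side has second moment $(D-m_0)/D^2$. Consequently,
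$$
\frac{\gamma^2\mathcal I_{11}}{\tau^2}=\frac{D-m_0}{D^2}-\kappa^2(1-m_0)=\frac{\kappa\rho_*(1+\rho_*)-\kappa^2\rho_*}{1-\kappa+\rho_*}=\kappa\rho_* .
$$
This is the equality in (5). For the inequality, Jensen's inequality gives
$$
n^{-1}\mathbb E\|(I-P)\bar e\|^2\le n^{-1}\mathbb E\|(I-P)e\|^2=\mathbb E\{(1-P_{11})\Lambda'(\gamma u_1)\},
$$
and the right side tends to $(1-\kappa)\mathbb E\Lambda'(\gamma U)$. □

**Proof of Corollary 2.** We use a Cauchy–Schwarz argument of the kind in [4, 23] and check that equality is impossible. Put $\rho=\mu_*^2\gamma^2/(\kappa\sigma_*^2)$. Then $S=\sqrt\kappa\,\sigma_*W$ and $v_{ML}=\gamma^2/(\kappa\rho\tau^2)$.

Let $\psi_0=\psi/(\kappa\sigma_*)$, a bounded function of $(Y,W)$. From (6) and Gaussian integration by parts in $Z$,
$$
\mathbb E\psi_0^2=1,\qquad \mathbb E(\psi_0\bar U)=0,\qquad \mathbb E(\psi_0W)=-\sqrt\kappa .
$$
Let $W^\perp=W-\sqrt\rho\,\bar U/(1-m(\rho))$. Since $\mathbb E(W\bar U)=\sqrt\rho$,
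$$
\kappa=\{\mathbb E(\psi_0W^\perp)\}^2\le\mathbb E(W^\perp)^2=1+\rho-\frac\rho{1-m(\rho)}=1-\Psi(\rho).
$$
Equality requires $W^\perp$ to be proportional to $\psi_0$, and hence bounded.

By (14), which holds for every $\rho$, $\bar U$ differs from $\sqrt\rho\,W/(1+\rho)$ by a bounded variable. So $W^\perp$ differs by a bounded variable from
$$
\Big(1-\frac{\rho}{(1+\rho)(1-m(\rho))}\Big)W .
$$
The coefficient is positive because $m(\rho)<1/(1+\rho)$. Thus $W^\perp$ is unbounded and $\Psi(\rho)<1-\kappa$. By Theorem 4, $\rho<\rho_*$, and so $v_{ML}>v$. □
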